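\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}

\newcounter{para}[section]
\renewcommand\thepara{\thesection.\arabic{para}}
\newcommand\about[1]{\par\medskip\noindent\refstepcounter{para}%
  \textbf{\thepara. #1.}\ }

\newcommand\CC{\mathbb C}
\newcommand\ZZ{\mathbb Z}
\newcommand\RR{\mathbb R}
\newcommand\gl{\mathfrak{gl}}
\newcommand\g{\mathfrak g}
\newcommand\tg{\tilde{\mathfrak g}}
\newcommand\h{\mathfrak h}
\newcommand\fa{\mathfrak a}
\newcommand\fb{\mathfrak b}
\newcommand\fc{\mathfrak c}
\newcommand\fk{\mathfrak k}
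\newcommand\fm{\mathfrak m}
\newcommand\fn{\mathfrak n}
\newcommand\fq{\mathfrak q}
\newcommand\fr{\mathfrak r}
\newcommand\ft{\mathfrak t}
\newcommand\fu{\mathfrak u}
\newcommand\fw{\mathfrak w}
\newcommand\fS{\mathfrak S}
\newcommand\cB{\mathcal B}
\newcommand\cD{\mathcal D}
\newcommand\cH{\mathcal H}
\newcommand\cK{\mathcal K}
\newcommand\cL{\mathcal L}
\newcommand\cM{\mathcal M}
\newcommand\cO{\mathcal O}
\newcommand\cQ{\mathcal Q}
\newcommand\cW{\mathcal W}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\Ann{Ann}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\sh{sh}
\DeclareMathOperator\ch{ch}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\SO{SO}

\title[Branching for arbitrary simple modules]
{Multiplicity one and Gelfand-Tsetlin branching for arbitrary simple modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

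\begin{document}

\begin{abstract}
We prove that a simple $\gl_{n+1}$-module contains each simple $\gl_n$-module
at most once as a submodule, with no finiteness assumption on either module.
We classify, in terms of simple $\gl_n$-modules, all simple
$\gl_{n+1}$-modules in which the center of $U(\gl_n)$ has an eigenvector. Those
with a given annihilator lying over a given simple $\gl_n$-module are counted by
the partitions that interlace the Robinson-Schensted shapes of the two
annihilators. As an application, we find the number of simple Gelfand-Tsetlin
modules with any prescribed annihilator in any block.
\end{abstract}

\maketitle

\section{Introduction}

Let $\g=\gl(n+1,\CC)$ and $\h=\gl(n,\CC)$. A finite-dimensional simple
$\g$-module contains each simple $\h$-module at most once, and the ones that
occur are described by interlacing inequalities. Gelfand-Tsetlin bases are
obtained by iterating this fact. The theory of Gelfand-Tsetlin modules
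\cite{DFO94} studies what remains of this picture for infinite-dimensional
modules on which the centers of all the algebras $U(\gl(k,\CC))$ act locally
finitely. Futorny and Ovsienko \cite{FO14} bounded the number of simple modules
containing a given Gelfand-Tsetlin character, as well as the multiplicity of the
character. Futorny, Grantcharov, Ramirez and Zadunaisky \cite{FGRZ18} showed
that the multiplicity bound is attained in every block. The simple
Gelfand-Tsetlin modules were classified by means of KLRW algebras in
\cite{KTWWY19,Web19}, and an algorithm for their characters was given in
\cite{SW20}.

These results require finiteness along the whole chain of subalgebras. In this
paper we consider a single step of the chain and allow \emph{arbitrary} simple
modules, which need not be weight modules, holonomic, or related to any real
group. The classical proof of multiplicity one, based on the commutativity of
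$U(\g)^{\h}$, breaks down here because it only detects direct summands.
Restrictions are far from semisimple already for the modules of \cite{FGRZ18},
and the tensor product of a simple module with a finite-dimensional one may have
infinite length \cite{Sta85}. Nevertheless, both multiplicity one and
interlacing persist.

Call a simple $\h$-module a \emph{translate} of a simple $\h$-module $N$ if it
is a quotient of $E\otimes N$ for some finite-dimensional rational
$\GL(n,\CC)$-module $E$. This is an equivalence relation
(Proposition \ref{P:translates}). Our first main result is the following.

\begin{Theorem}\label{T:A}
Let $M$ be a simple $\g$-module and $N$ a simple $\h$-module.
\begin{itemize}
\item[(i)] We have $\dim\Hom_\h(N,M)\le 1$.
\item[(ii)] The module $M$ has a simple $\h$-submodule if and only if the center
of $U(\h)$ has an eigenvector in $M$. In that case every nonzero $\h$-submodule
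of $M$ contains a simple one, the simple $\h$-submodules are translates of one
another, and no two of them have the same annihilator.
\item[(iii)] The number of simple $\g$-modules that have a given central
character and contain $N$ depends on $N$ only through its annihilator, and is
at most $\sum_{k}\binom nk\binom{n+1}k k!$.
\end{itemize}
\end{Theorem}

We say that $M$ \emph{lies over} $N$ if it contains a translate of $N$. By part
(ii), a simple $\g$-module in which the center of $U(\h)$ has an eigenvector
lies over exactly one translation class. To classify such modules it is
therefore enough to list those lying over a fixed $N$.

A \emph{relative bimodule} is a $(U(\g),U(\h))$-bimodule on which the adjoint
action of $\h$ integrates to a rational action of $\GL(n,\CC)$. The
Robinson-Schensted algorithm attaches to a primitive ideal $I$ a partition
$\sh_c(I)$ for each $c\in\CC/\ZZ$, see \S\ref{shapes}. For partitions
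$\gamma,\alpha$ we write $\gamma\prec\alpha$ if
$\alpha_1\ge\gamma_1\ge\alpha_2\ge\gamma_2\ge\cdots$. The classification reads
as follows.

\begin{Theorem}\label{T:B}
Let $N$ be a simple $\h$-module with annihilator $I$.
\begin{itemize}
\item[(i)] If $Y$ is a simple relative bimodule with right annihilator $I$, then
$Y\otimes_{U(\h)}N$ has a unique simple quotient $M(Y,N)$ up to isomorphism.
The assignment $Y\mapsto M(Y,N)$ is a bijection from the isomorphism classes of
such $Y$ to those of simple $\g$-modules lying over $N$.
\item[(ii)] The annihilator of $M(Y,N)$ is the left annihilator of $Y$. The
multiplicity of a translate $N'$ of $N$ in $M(Y,N)$, either as a submodule or as
a subquotient, depends only on $Y$ and $\Ann N'$.
\item[(iii)] Let $J$ be a primitive ideal of $U(\g)$, and put
$\alpha^c=\sh_c(I)$, $\beta^c=\sh_c(J)$. The number of simple $\g$-modules with
annihilator $J$ lying over $N$ equals the number of families of partitions
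$(\gamma^c)_{c\in\CC/\ZZ}$ with $\gamma^c\prec\alpha^c$ and
$\gamma^c\prec\beta^c$, namely
\[
\prod_{c\in\CC/\ZZ}\ \prod_{i\ge1}
\max\bigl\{0,\ \min(\alpha^c_i,\beta^c_i)
-\max(\alpha^c_{i+1},\beta^c_{i+1})+1\bigr\}.
\]
\end{itemize}
\end{Theorem}

The proof has two independent ingredients. In Section \ref{S:hw} we use
$\cD$-modules to show that in any simple $\g$-module the $\h$-highest weight
vectors of a given weight span at most a line. This part also applies to
$\mathfrak{so}(n+1,\CC)\supset\mathfrak{so}(n,\CC)$. In Sections
\ref{S:translates} and \ref{S:class} we show that $N$ can be exchanged for a
highest weight module with the same annihilator.

The multiplicity one theorems of Aizenbud and Gourevitch \cite{AG09} and of Sun
and Zhu \cite{SZ12} are the analytic counterparts of Theorem \ref{T:A}(i); they
concern continuous quotients of smooth representations of real groups. On the
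algebraic side, Kobayashi \cite{Kob12} proved that restrictions of generalized
Verma modules for these pairs are generically multiplicity free, and Kitagawa
\cite{Kit24} studied discretely decomposable restrictions through the action of
$U(\g)^\h$. The idea of exchanging a simple module for a highest weight module
with the same annihilator comes from the work of Khomenko, Mazorchuk and
Stroppel on generalized Verma modules \cite{KM04,MS08}. Section
\ref{S:translates} overlaps with the work of Chen, Coulembier and Mazorchuk
\cite{CCM21}, who proved that $E\otimes N$ has an essential socle in type $A$.
Triples $\alpha\succ\gamma\prec\beta$ appear in Travkin's mirabolic
Robinson-Schensted-Knuth correspondence \cite{Tra09}, and the Weyl group
representation of Proposition \ref{P:coh} is an analogue of the Hecke bimodule
studied there. The principle that branching multiplicities along a coherent
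family are governed by linear inequalities appears in \cite{Kob26}.

In the last section we return to Gelfand-Tsetlin modules and count those with a
given annihilator in a given block. Summing over annihilators we recover the
numbers $20$, $259$ and $6005$ recorded in \cite{SW20}.

\section{Preliminaries on primitive ideals and their shapes}

\about{Notation}
In Sections 2, 3 and \ref{S:translates}, $K$ is a finite product of complex
general linear groups, $\fk$ is its Lie algebra and $U=U(\fk)$. We write
$Z(\fk)$ for the center of $U$. The letter $E$ always stands for a
finite-dimensional rational module. Weights are written in the standard
coordinates, $\rho$ is the half-sum of the positive roots, $L(\nu)$ is the
simple module of highest weight $\nu$, and $I(\nu)=\Ann L(\nu)$. For an ideal
$I$ we denote by $d(I)$ the Gelfand-Kirillov dimension of $U/I$.

The multiplicity $[V:N]$ of a simple module $N$ in a module $V$ is the supremum,
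over all finite filtrations of $V$, of the number of factors isomorphic to $N$.
It is additive in short exact sequences, and it equals the supremum of the
multiplicities in the finitely generated submodules. The same notation is used
for bimodules. We use freely that simple modules have only scalar endomorphisms.

\about{Shapes}\label{shapes}
Let $\nu\in\CC^m$ be a weight of $\gl(m,\CC)$ and let $c\in\CC/\ZZ$. Take the
subsequence of $(\nu_1-1,\dots,\nu_m-m)$ formed by the terms lying in $c$. We
denote by $\sh_c(\nu)$ its Robinson-Schensted shape, whose first part is the
length of a longest weakly increasing subsequence. The \emph{shape} $\sh(\nu)$
is the family of all the $\sh_c(\nu)$. For a product of general linear groups we
take one such family for each factor.

The integral Weyl group $W$ of $\nu$ is a product of symmetric groups, one for
each factor of $K$ and each $c$. Thus $\sh(\nu)$ labels an irreducible
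representation $[\sh(\nu)]$ of $W$, with one-row partitions labelling trivial
representations. If $\nu+\rho$ is regular then $W$ acts by coherent continuation
on the span of the classes $[L(\nu')]$ with $\nu'+\rho\in W(\nu+\rho)$. For a
simple reflection $s$ of $W$, the element $1+s$ acts as the wall-crossing
functor.

We need the following classical results of Duflo, Joseph, Vogan, and Kazhdan and
Lusztig; see \cite{Jos78}, \cite{Vog79}, \cite[Theorem 1.4]{KL79} and
\cite[Kapitel 5, 7, 14, 16]{Jan83}.

\begin{Theorem}\label{T:shapes}
\begin{enumerate}[(a)]
\item The primitive ideals with the central character of $L(\nu)$ are the
$I(\nu')$ with $\nu'+\rho\in W(\nu+\rho)$. The shape of $\nu$ depends only on
$I(\nu)$, and is called the shape of this ideal. Every shape occurs with some
regular central character.
\item Consider the composition factors $L(\nu')$ of the modules
$E\otimes L(\nu)$ such that $d(I(\nu'))=d(I(\nu))$. Their annihilators are
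exactly the primitive ideals of shape $\sh(\nu)$.
\item If $\nu+\rho$ is regular, then those of these factors that have the
central character of $L(\nu)$ span, modulo simple modules with a smaller value
of $d$, the representation $[\sh(\nu)]$ of $W$.
\end{enumerate}
\end{Theorem}

\section{Background on Harish-Chandra bimodules}

\about{Small modules}\label{small}
By a \emph{bimodule} we mean a $U$-bimodule whose adjoint action integrates to a
rational action of $K$. The facts in this paragraph can be found in \cite{BG80}
and \cite[Kapitel 6, 7, 10]{Jan83}. A finitely generated bimodule is a quotient
of some $E\otimes U$. It is finitely generated on each side, and $d$ takes the
same value on its two annihilators. If it has a central character on one side
then it has finite length. The annihilators of a simple bimodule are primitive,
and there are finitely many simple bimodules with given central characters.
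If $I$ is primitive then $d(I')<d(I)$ for $I'\supsetneq I$, and $R=U/I$ has a
smallest nonzero ideal $\fr$, which satisfies $\fr^2=\fr$. We write $R_i,\fr_i$
for the objects attached in this way to a primitive ideal $I_i$.

\begin{Definition}
Fix an integer $d\geq 0$. A module is \emph{small} if $d(\Ann V)<d$ for each of
its nonzero finitely generated submodules $V$. A bimodule is small if it is
small as a left module.
\end{Definition}

The class of small modules is closed under subquotients, extensions and sums. It
is also closed under $E\otimes-$, because
$E\otimes V=(E\otimes U/\Ann V)\otimes_UV$. If $I$ is primitive with $d(I)=d$,
then an $R$-module $V$ is small if and only if $\fr V=0$, and a bimodule $X$
with $XI=0$ is small if and only if $X\fr=0$.

\about{Bimodules between two primitive quotients}
Let $K'=[K,K]$. Let $\mathbb O$ be a nilpotent orbit in its Lie algebra, $\cW$
the corresponding finite $W$-algebra, and $Q\subset K'$ the centralizer of an
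$\mathfrak{sl}_2$-triple for $\mathbb O$. The Lie algebra of $Q$ embeds in
$\cW$, and it acts on $Q$-equivariant $\cW$-bimodules by commutators. We recall
Losev's theorem \cite[Theorem 1.3.1]{Los11}.

\begin{Theorem}\label{T:losev}
There is an exact tensor functor $X\mapsto X_\dagger$ from Harish-Chandra
bimodules of $[\fk,\fk]$ supported on $\overline{\mathbb O}$ to
finite-dimensional $Q$-equivariant $\cW$-bimodules. It is compatible with
annihilators and sends $U/I$ to a quotient algebra $\cW/I_\dagger$. It
identifies the quotient category by the bimodules supported on
$\overline{\mathbb O}\setminus\mathbb O$ with a full subcategory closed under
subquotients.
\end{Theorem}

For primitive ideals $I_1,I_2$ with $d(I_1)=d(I_2)=d$, let $\cH(I_1,I_2)$ be the
category of finitely generated bimodules $X$ with $I_1X=0=XI_2$. The next
statement is particular to type $A$.

\begin{Proposition}\label{P:typeA}
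Let $S\in\cH(I_1,I_2)$ be simple and not small.
\begin{enumerate}[(a)]
\item An object of $\cH(I_1,I_2)$ without nonzero small subobjects or quotients
is a direct sum of copies of $S$. In particular $S$ is determined by $I_1$ and
$I_2$.
\item There is a simple, non-small $S'\in\cH(I_2,I_1)$, and there are
surjections $S'\otimes_US\to\fr_2$ and $S\otimes_US'\to\fr_1$ with small
kernels.
\end{enumerate}
\end{Proposition}
\begin{proof}
The center of $\fk$ acts by fixed scalars on each side of the objects of
$\cH(I_1,I_2)$. We may therefore view them as bimodules of $[\fk,\fk]$. Since
the center of $K$ is connected, it acts on all of them by one character, and
hence so does the center $Z(K')$ of $K'$. By \cite{Jos85} the associated
varieties of $R_1$ and $R_2$ are closures of nilpotent orbits. Both contain that
of $S$, which has the same dimension, so all three equal one closure
$\overline{\mathbb O}$.

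In type $A$ we have $Q=Q^\circ Z(K')$. Hence all $\cW$-subbimodules of the
objects $X_\dagger$, $X\in\cH(I_1,I_2)$, are $Q$-stable, and all $\cW$-bimodule
maps between them are $Q$-equivariant. The same is true for $\cH(I_i,I_i)$.
Since $R_i$ is simple modulo small bimodules, $(R_i)_\dagger$ is a simple
algebra, say $\End(V_i)$. It follows that each $X_\dagger$ is a multiple of
$\Hom(V_2,V_1)$, and that $S_\dagger=\Hom(V_2,V_1)$. So $X$ is a multiple of $S$
in the quotient category. Between objects without small subobjects or quotients,
morphisms in the quotient category are ordinary morphisms. This proves (a).

Matrix transposition defines an antiautomorphism of $U$. It fixes every
primitive ideal, because $L(\nu)$ is its own contragredient. Using it to
exchange the two sides of $S$ we obtain $S'$. The bimodule $S'\otimes_US$ has no
nonzero small quotient, since $S\fr_2=S$, and
$(S'\otimes_US)_\dagger=\End(V_2)$. By (a), its quotient by its largest small
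subbimodule is $\fr_2$. The other product is treated in the same way.
\end{proof}

\section{Highest weight vectors in simple modules}\label{S:hw}

In this section $(G,H)$ is either $(\GL(n+1,\CC),\GL(n,\CC))$ or
$(\SO(n+1,\CC),\SO(n,\CC))$, with Lie algebras $\g\supset\h$. We fix a Borel
subgroup $B\subset H$ with Lie algebra $\fb=\ft\oplus\fn$, and denote by $\cB$
the flag variety of $G$. Orthogonal complements are taken for the trace form,
and $\fq=\h^\perp$. We use three properties of these pairs: $\h$ acts faithfully
on $\fq$; $\dim B=\dim\cB$; and $B$ has finitely many orbits on $\cB$. The last
one holds because $(G\times H)/H$ is spherical \cite{Bri86}.

\about{The conormal space to an orbit}\label{conormal}
For $x\in\cB$ let $\fb_x\subset\g$ be the corresponding Borel subalgebra and
$\fn_x=[\fb_x,\fb_x]$. Given a $B$-orbit $O$, choose $x\in O$ so that a maximal
torus of its stabilizer has Lie algebra $\fa\subset\ft$. Then
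\[
\fb\cap\fb_x=\fa\oplus\fu,\qquad\text{where }\fu=\fn\cap\fn_x .
\]
The conormal space to $O$ at $x$ is
$\fc=(\fb+\fb_x)^\perp=\fn_x\cap(\fn\oplus\fq)$. If $\fw$ denotes its projection
to $\fq$, we have an exact sequence of $(\fa\oplus\fu)$-modules
\begin{equation}\label{E:seq}
0\to\fu\to\fc\to\fw\to0 .
\end{equation}

\begin{Lemma}\label{L:conormal}
Let $k=\dim\fa$.
\begin{enumerate}[(a)]
\item The space $\fw$ has dimension $k$, and its weights $w_1,\dots,w_k$ form a
basis of $\fa^*$. The nonzero $\fa$-weights of $\fq$ are the $\pm w_i$, each
with multiplicity one.
\item There is $z\in\fa$ all of whose eigenvalues on $\fc$ are positive.
\end{enumerate}
\end{Lemma}
\begin{proof}
Since $\dim B=\dim\cB$, the codimension $\dim\fc$ of $O$ equals
$\dim\fa+\dim\fu$. Hence $\dim\fw=k$. In the Grothendieck group of
$\fa$-modules modulo trivial ones we have $\fc^*=\fn_x^*-\fn+\fu$, and therefore
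\[
\fw+\fw^*=(\fn_x+\fn_x^*)-(\fn+\fn^*)=\g-\h=\fq .
\]
As $\fa$ acts faithfully on $\fq$, the $k$ weights of $\fw$ span $\fa^*$. This
proves (a).

By (a), the orthogonal complement of $\fw$ in $\fq$ is $\fw\oplus\fq^\fa$. We
claim that $\fu$ maps it into $\fw$. An element $v$ of this complement is
orthogonal to $\fc$, so $v=p+q$ with $p\in\fb_x$ and $q\in\fb$. For $u\in\fu$,
the element $[u,p]=[u,v]-[u,q]$ lies both in $\fn_x$ and in $\fq\oplus\fn$. So
it lies in $\fc$, and its projection $[u,v]$ lies in $\fw$, as claimed.

By Lie's theorem we can number the $w_i$ so that $\fu$ maps the $w_i$-weight
space of $\fw$ into the sum of the preceding ones. Define $z$ by
$w_i(z)=k+1-i$. Its eigenvalues on $\fq$, and hence on $\h$, are integers.
Moreover, $\fu$ maps each $z$-eigenspace of $\fw\oplus\fq^\fa$ into the sum of
those with strictly larger eigenvalues. Suppose $u\in\fu$ satisfies $[z,u]=eu$
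with $e\le0$. Then $u$ kills $\fw\oplus\fq^\fa$, so by skew-symmetry
$[u,\fq]\subset\fw$. Since $u$ does not raise eigenvalues, it also kills the
negative eigenspaces of $\fq$. Thus $u=0$ by faithfulness, and (b) follows from
\eqref{E:seq}.
\end{proof}

From \eqref{E:seq} we obtain the identity of formal $\fa$-characters
\begin{equation}\label{E:euler}
\sum_{j,q\ge0}(-1)^q\ch\bigl(\Lambda^q\fu^*\otimes\Sym^j\fc^*\bigr)
=\ch\Sym\fw^*=\sum_{m\in\ZZ_{\ge0}^k}e^{-m_1w_1-\dots-m_kw_k}.
\end{equation}
By part (b) of the lemma each weight occurs in only finitely many terms on the
left. By part (a) each weight occurs at most once on the right.

\about{Cohomology of simple Verma modules}
The next proof is modelled on the vanishing argument of semi-infinite cohomology
\cite{Vor93}: the module is cofree along $\fu$ and free in the remaining
directions.

\begin{Proposition}\label{P:cohomology}
Let $\Delta$ be a simple Verma module of $\g$ relative to $\fb_x$, let
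$\mu\in\ft^*$, and let $r=\dim O$. Then
$\dim H^r(\fb,\Delta\otimes\CC_{-\mu})\le1$.
\end{Proposition}
\begin{proof}
Put $\Delta'=\Delta\otimes\CC_{-\mu}$. Let $\fm$ be the sum of $\fn$ and a
complement of $\fa$ in $\ft$. It is an ideal of $\fb=\fa\oplus\fm$, with
$\fm\cap\fb_x=\fu$ and $\dim\fm/\fu=r$.

Being simple, $\Delta$ is isomorphic to its contragredient, so it is isomorphic
to $\CC[\exp\fn_x]$ as an $\fn_x$-module. Hence $\Delta$ is an injective
rational module of the unipotent group $\exp\fu$, and so is its tensor product
with any rational module. In the Hochschild-Serre spectral sequence of the
subalgebra $\fu\subset\fm$ \cite{HS53},
\[
E_1^{p,q}=H^q\bigl(\fu,\Lambda^p(\fm/\fu)^*\otimes\Delta'\bigr)
\ \Longrightarrow\ H^{p+q}(\fm,\Delta'),
\]
the terms with $q>0$ or $p>r$ therefore vanish. Thus $H^i(\fm,\Delta')=0$ for
$i>r$.

Now filter $\Delta$ by the $\fb$-submodules $U(\fb)U_j(\g)v$, where $v$ is the
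highest weight vector and $U_j(\g)$ is the standard filtration. Since
$\g/(\fb+\fb_x)=\fc^*$, the PBW theorem shows that the $j$-th factor of
$\Delta'$ is $U(\fm)\otimes_{U(\fu)}\Sym^j\fc^*$, twisted by a character of
$\fa$ that does not depend on $j$. By Poincar\'e duality for $\fm$, Shapiro's
lemma, and Poincar\'e duality for $\fu$, the $i$-th $\fm$-cohomology of this
factor is
\[
H^{i-r}(\fu,\Sym^j\fc^*)\otimes\CC_\kappa
\]
for some $\kappa\in\fa^*$ independent of $i$ and $j$. Cohomology commutes with
direct limits, so $H^i(\fm,\Delta')=0$ for $i<r$ as well.

It follows that $H^r(\fb,\Delta')=H^r(\fm,\Delta')^\fa$. As $\fa$ acts
semisimply on the cochain complex, the dimension of this space is $(-1)^r$ times
the Euler characteristic of the zero weight part of the complex. Only finitely
many $j$ contribute to it, and the result is the coefficient of $e^{-\kappa}$ in
\eqref{E:euler}, which is $0$ or $1$.
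\end{proof}

\about{Uniqueness of highest weight vectors}
For a $\g$-module $M$ and $\mu\in\ft^*$, the space of $\h$-highest weight
vectors of weight $\mu$ is $\Hom_\fb(\CC_\mu,M)$.

\begin{Theorem}\label{T:hw}
For every simple $\g$-module $M$ we have $\dim\Hom_\fb(\CC_\mu,M)\le1$. The
number of simple $M$ with a given central character for which this space is
nonzero is at most the number of $B$-orbits on $\cB$.
\end{Theorem}
\begin{proof}
Fix a central character. By \cite{BB81} there is a sheaf $\cD$ of twisted
differential operators on $\cB$ for which taking global sections is exact and
gives a bijection between the simple $\cD$-modules with nonzero sections and the
simple $\g$-modules with this central character. The sections of the simple
$\cD$-module $\delta_x$ supported at $x$ form a Verma module $\Delta$ relative
to $\fb_x$, which is therefore simple.

Put $\cQ=\cD\otimes_{U(\fb)}\CC_\mu$, so that
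$\Hom_\cD(\cQ,\cM)=\Hom_\fb(\CC_\mu,\Gamma(\cM))$. The symbols of a basis of
$\fb$ cut out the union $\Sigma\subset T^*\cB$ of the conormal bundles to the
$B$-orbits. This set has codimension $\dim\fb$, so the symbols form a regular
sequence. Hence $\cQ$ is holonomic, its characteristic variety lies in $\Sigma$,
and it is resolved by the Chevalley-Eilenberg complex
$\cD\otimes\Lambda^\bullet\fb\otimes\CC_\mu$. In particular the support of a
simple quotient of $\cQ$ is the closure of an orbit. It is enough to prove that
for each orbit $O$
\begin{equation}\label{E:sum}
\sum_{\cM}\dim\Hom_\cD(\cQ,\cM)\le1,
\end{equation}
where $\cM$ runs over the simple $\cD$-modules with support $\overline O$.

Take $x\in O$ as in \S\ref{conormal} and put $r=\dim O$. All $\Ext$ groups below
are computed on a small affine neighborhood of $x$, on which $\cD$ is untwisted.
Let $\cK$ be a subquotient of $\cQ$ and $\cK^*$ its holonomic dual. Since
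$\delta_x=\cD\otimes_\cO\CC_x$ is self-dual,
\[
\Ext^i_\cD(\cK,\delta_x)=\Ext^i_\cD(\delta_x,\cK^*)=\Ext^i_\cO(\CC_x,\cK^*).
\]
Let $Z$ be the zero set of $r$ functions that restrict to local coordinates on
$O$ centered at $x$. Near $x$ it is smooth and transversal to all $B$-orbits,
hence noncharacteristic for $\cK^*$. By \cite[Theorem 2.4.6]{HTT08} and the
Koszul resolution of $\cO_Z$, the group $\Ext^i_\cO(\cO_Z,\cK^*)$ is zero for
$i\ne r$ and is the restriction $\cK^*|_Z$ for $i=r$. Consequently
\[
\Ext^{r-1}_\cD(\cK,\delta_x)=0,\qquad
\Ext^{r}_\cD(\cK,\delta_x)=\Hom_{\cO_Z}(\CC_x,\cK^*|_Z).
\]
If the support of $\cK$ is $\overline O$, then by Kashiwara's theorem $\cK^*$
is, near $x$, the direct image of a nonzero connection on $O$. In this case
$\cK^*|_Z$ is nonzero and supported at $x$, so $\Ext^r_\cD(\cK,\delta_x)\ne0$.

Suppose \eqref{E:sum} fails. Then there is a surjection
$\cQ\to\cM_1\oplus\cM_2$, where $\cM_1,\cM_2$ are simple, possibly isomorphic,
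with support $\overline O$. The vanishing of $\Ext^{r-1}$ for its kernel gives
an injection
\[
\Ext^r_\cD(\cM_1\oplus\cM_2,\delta_x)\hookrightarrow
\Ext^r_\cD(\cQ,\delta_x)=H^r(\fb,\Delta\otimes\CC_{-\mu}).
\]
The space on the left has dimension at least two, which contradicts Proposition
\ref{P:cohomology}.
\end{proof}

\section{Translates of a simple module}\label{S:translates}

We return to a product $K$ of general linear groups, and define translates as in
the introduction. Throughout this section $N$ is a simple $U$-module,
$I=\Ann N$, and smallness refers to $d=d(I)$. Note that $\fr N=N$, so
$X\otimes_UN=0$ for every small bimodule $X$ with $XI=0$. We denote by
$\mathcal S(I)$ the set of isomorphism classes of simple bimodules with right
annihilator $I$.

\about{Tensoring with a simple bimodule}
We first attach a simple module to each element of $\mathcal S(I)$.

\begin{Lemma}\label{L:top}
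Let $S\in\mathcal S(I)$ have left annihilator $I_1$, and put $P=S\otimes_UN$.
Then all proper submodules of $P$ are small, and $P$ has a unique simple
quotient $N_S$, whose annihilator is $I_1$. For every nonzero quotient $V$ of
$P$ we have $\dim\Hom_U(P,V)=1$.
\end{Lemma}
\begin{proof}
Consider first $\widetilde N=\fr\otimes_UN$. The kernel of the surjection
$\widetilde N\to N$ is killed by $\fr$, because
$a\sum b_i\otimes v_i=a\otimes\sum b_iv_i$ for $a\in\fr$. A submodule that is
not contained in this kernel maps onto $N$, so it contains
$\fr\widetilde N=\widetilde N$. Thus every proper submodule of $\widetilde N$ is
killed by $\fr$.

Let $S'$ be as in Proposition \ref{P:typeA}. Then
$S'\otimes_UP\cong\widetilde N$, so $P\ne0$. For each $R_1$-module $V$ there is
a natural map $S\otimes_US'\otimes_UV\to V$ with image $\fr_1V$. Let
$V\subset P$ be a submodule with $\fr_1V\ne0$. By naturality, the map
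$S'\otimes_UV\to S'\otimes_UP$ is nonzero. Its image is not killed by $\fr$,
since $\fr S'=S'$, so the map is onto. Tensoring with $S$ we find
$\fr_1V=\fr_1P=P$.

Hence the elements of $P$ killed by $\fr_1$ form the largest proper submodule.
The quotient $N_S$ is not killed by $\fr_1$, so its annihilator is $I_1$.
Finally, a nonzero quotient $V$ of $P$ maps onto $N_S$ with small kernel, and
$P$ has no nonzero map to a small module. Thus $\Hom_U(P,V)$ embeds in
$\Hom_U(P,N_S)=\CC$.
\end{proof}

In particular $N_\fr=N$. By Proposition \ref{P:typeA}(a), the modules $N_S$ have
pairwise distinct annihilators.

\about{Bimodules of linear maps}
For modules $V',V$ let $\cL(V',V)$ be the bimodule of all elements of
$\Hom_\CC(V',V)$ that generate a finite-dimensional rational $K$-module under
the adjoint action. No nonzero element of $\cL(N,V)$ is killed by $\fr$ on the
right, so $\cL(N,V)$ has no nonzero small subbimodule. For a subbimodule
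$X\subset\cL(N,V)$ we denote by $XN\subset V$ the image of $X\otimes_UN$. The
next lemma says that $XN$ determines $X$ up to a small bimodule.

\begin{Lemma}\label{L:density}
Let $V$ be any module.
\begin{enumerate}[(a)]
\item If $X_1\subset X_2\subset\cL(N,V)$ are subbimodules and $X_1N=X_2N$, then
$X_2\fr\subset X_1$.
\item For every subbimodule $X\subset\cL(N,V)$ and every $S\in\mathcal S(I)$ we
have $[XN:N_S]=[X:S]$. All other simple subquotients of $XN$ are small.
\item If $XN$ has no nonzero small submodule, then each of its nonzero
submodules contains some $N_S$.
\end{enumerate}
\end{Lemma}
\begin{proof}
If $X'\subset X_2$ is finitely generated then so is $X'N$, and hence
$X'N\subset X''N$ for a finitely generated $X''\subset X_1$. Passing to the pair
$X''\subset X''+X'$, we may assume in (a) that $X_1$ and $X_2$ have finite
length. We use induction on the length of $X_1$, the case $X_1=0$ being clear.

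Let $S\subset X_1$ be a simple subbimodule, so $S\in\mathcal S(I)$. Let $I_1$ be
its left annihilator, and put $X_0=\{\varphi\in X_2\mid\varphi(N)\subset SN\}$.
Then $X_0\fr$ is an object of $\cH(I_1,I)$ without small subobjects or
quotients, so it is a multiple of $S$. By Lemma \ref{L:top}, the space of
bimodule maps $S\to\cL(N,SN)$, which is $\Hom_U(S\otimes_UN,SN)$, has dimension
one. Therefore $X_0\fr=S$. The kernel of $X_2\to\cL(N,V/SN)$ is $X_0$, and the
image of $X_1$ under this map has smaller length than $X_1$. By induction
$X_2\fr\subset X_1+X_0$. Multiplying by $\fr$ we get $X_2\fr\subset X_1+S=X_1$,
which proves (a).

Suppose $X$ is finitely generated, with composition series $(X_i)$. The module
$X_iN/X_{i-1}N$ is a quotient of $(X_i/X_{i-1})\otimes_UN$. It is zero if
$X_i/X_{i-1}$ is small, and by (a) it is nonzero otherwise. By Lemma
\ref{L:top}, $XN$ has a finite filtration in which each $N_S$ occurs $[X:S]$
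times and all other factors are small. This gives (b). For (c), the first
nonzero intersection of a submodule with this filtration embeds in one of the
factors, and it is not small, so it is some $N_S$. For general $X$, both
statements follow by taking unions.
\end{proof}

\begin{Proposition}\label{P:translates}
\begin{enumerate}[(a)]
\item The translates of $N$ are the modules $N_S$ with $S\in\mathcal S(I)$.
Being a translate is an equivalence relation.
\item For $S,T\in\mathcal S(I)$ we have $[E\otimes N_S:N_T]=[E\otimes S:T]$, and
all other simple subquotients of $E\otimes N_S$ are small.
\item The map $N'\mapsto\Ann N'$ is a bijection from the translates of $N$ to
the primitive ideals having the same shape as $I$.
\end{enumerate}
\end{Proposition}
\begin{proof}
A simple module $N'$ is a translate of $N$ if and only if $\cL(N,N')\ne0$. This
holds if and only if some $S\in\mathcal S(I)$ embeds in $\cL(N,N')$, that is, if
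and only if $N'\cong N_S$. The relation is clearly reflexive and transitive. It
is symmetric because $S'\otimes_UN_S$ is a nonzero quotient of $\widetilde N$,
and so maps onto $N$. Part (b) is Lemma \ref{L:density}(b) for
$E\otimes S\subset\cL(N,E\otimes N_S)$.

The map in (c) is injective. Its image is the set of left annihilators of the
elements of $\mathcal S(I)$, which depends only on $I$. So we may take
$N=L(\nu)$. By (b), the translates are then the modules considered in Theorem
\ref{T:shapes}(b), and we are done.
\end{proof}

\section{The classification and a proof of multiplicity one}\label{S:class}

From now on $G=\GL(n+1,\CC)$ and $H=\GL(n,\CC)$. We put $\tg=\g\oplus\h$ and
embed $H$ diagonally in $G\times H$. The formula $(a,b)y=ay-yb$ identifies
relative bimodules with $(\tg,H)$-modules. In this section we apply the previous
one with $K=H$, so $U=U(\h)$, and we keep the notation $N,I,R,\fr$.

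\about{Simple modules lying over $N$}
We start by showing that tensoring with $N$ does not kill a bimodule of the
relevant kind.

\begin{Lemma}\label{L:nonzero}
Let $Y\ne0$ be a bimodule with $YI=0$ and without nonzero small subbimodules.
Then $Y\otimes_UN\ne0$.
\end{Lemma}
\begin{proof}
Let $X\subset Y$ be a finitely generated subbimodule. Its torsion part as a
right module over the prime noetherian ring $R$ is a subbimodule. This is
finitely generated on the left, so it is killed on the right by a single regular
element, hence by $\fr$. Thus $X$ is torsion free, and it embeds in a free right
$R$-module \cite[\S3.4]{MR01}. For $0\ne y\in X$ there is therefore a right
$R$-linear map $f\colon X\to R$ with $f(y)\ne0$. As $f(y)N\ne0$, the subspace
$y\otimes N$ of $X\otimes_UN$ is nonzero.

Fix a nonzero finitely generated $X_0\subset Y$. The module $X_0\otimes_UN$ is
finitely generated, and its image in $X\otimes_UN$ is nonzero for every finitely
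generated $X\supset X_0$. So its image in the direct limit $Y\otimes_UN$ is
nonzero.
\end{proof}

\begin{Theorem}\label{T:class}
Theorem \ref{T:B}(i) holds. Moreover, if $M=M(Y,N)$ then $\Ann M$ is the left
annihilator of $Y$, every nonzero $\h$-submodule of $M$ contains a translate of
$N$, and for all $S\in\mathcal S(I)$
\begin{equation}\label{E:mult}
\Hom_\h(N_S,M)\cong\Hom_{U\text{-}U}(S,Y),\qquad [M:N_S]=[Y:S].
\end{equation}
\end{Theorem}
\begin{proof}
Let $M$ be a simple $\g$-module with $\cL(N,M)\ne0$. Then $\cL(N,M)$ is a
relative bimodule, and each nonzero relative subbimodule $Y_1$ satisfies
$Y_1N=M$. By Lemma \ref{L:density}(a), $Y_1$ contains $Y_M:=\cL(N,M)\fr$. So
$Y_M$ is the unique simple relative subbimodule of $\cL(N,M)$. Its right
annihilator is $I$, and $M=Y_MN$ is a quotient of $Y_M\otimes_UN$.

Conversely, let $Y$ be a simple relative bimodule with right annihilator $I$.
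The elements killed by $\fr$ form a proper relative subbimodule, so Lemma
\ref{L:nonzero} applies. The $\g$-module $Y\otimes_UN$ is nonzero and finitely
generated, so it has a simple quotient $M$. For any such quotient $Y$ embeds in
$\cL(N,M)$, and hence $Y\cong Y_M$. If there were two nonisomorphic simple
quotients $M_1,M_2$, then $Y\otimes_UN$ would map onto $M_1\oplus M_2$. The
subbimodule $Y\oplus Y$ of $\cL(N,M_1\oplus M_2)$ and its diagonal would then
both have image $M_1\oplus M_2$. This contradicts Lemma \ref{L:density}(a),
since $Y\fr=Y$. Thus $Y\mapsto M(Y,N)$ is a bijection onto the set of simple $M$
with $\cL(N,M)\ne0$. This set contains all simple modules lying over $N$.

Let $M=M(Y,N)$, and identify $Y$ with $Y_M$. The equality $M=YN$ gives the
statement about annihilators and, by Lemma \ref{L:density}(b), the second
formula in \eqref{E:mult}. In particular $M$ is not small as an $\h$-module. If
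$V\subset M$ is a small $\h$-submodule then $U(\g)V$ is small, being a quotient
of $U(\g)\otimes V$ with the adjoint action on the first factor. Hence $V=0$. By
Lemma \ref{L:density}(c) every nonzero $\h$-submodule of $M$ contains a
translate of $N$, and so $M$ lies over $N$. Finally,
\begin{align*}
\Hom_\h(N_S,M)&=\Hom_\h(S\otimes_UN,M)\\
&=\Hom_{U\text{-}U}(S,\cL(N,M))=\Hom_{U\text{-}U}(S,Y).
\end{align*}
The first equality holds because $M$ has no small submodules, and the last one
because $S=S\fr$.
\end{proof}

Since $S$ is determined by $I$ and $\Ann N_S$, this also proves Theorem
\ref{T:B}(ii).

\about{Existence of simple submodules}
We next identify the simple $\g$-modules to which the classification applies.

\begin{Lemma}\label{L:finite}
A finitely generated $(\tg,H)$-module on which $Z(\tg)$ acts locally finitely
has finite length, and every simple $H$-module occurs in it with finite
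multiplicity.
\end{Lemma}
\begin{proof}
Finite length follows from localization \cite{BB81}, as $H$ has finitely many
orbits on the flag variety of $G\times H$. The hypotheses are preserved by
tensoring with finite-dimensional rational $(G\times H)$-modules \cite{Kos75}.
So it remains to show that $Y^H$ is finite dimensional when $Y$ is simple. If
$0\ne y\in Y^H$ then $Y=U(\g)y$, and so $Y^H=U(\g)^Hy$. Thus $Y^H$ is a simple
module over $U(\g)^H$. This algebra is commutative and generated by $Z(\g)$ and
$Z(\h)$ \cite{Kno90}, whence $\dim Y^H=1$.
\end{proof}

\begin{Proposition}\label{P:exists}
If $Z(\h)$ has an eigenvector in a simple $\g$-module $M$, then $M$ has a simple
$\h$-submodule.
\end{Proposition}
\begin{proof}
Let $V$ be the $\h$-submodule generated by an eigenvector, $\iota\colon V\to M$
the inclusion, and $Y=U(\g)\iota\subset\cL(V,M)$. As a $U$-bimodule, $Y$ is a
union of bimodules of finite length, so it is the direct sum of its generalized
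eigenspaces $Y_\psi$ for the left action of $Z(\h)$. Only finitely many simple
bimodules can occur in $Y_\psi$, and by Lemma \ref{L:finite} each occurs
finitely many times. So $Y_\psi$ has finite length. Hence $M=YV$ is the direct
sum of the finitely generated $\h$-modules $M_\psi=Y_\psi V$. In particular
there is a surjection $p\colon M\to N$ onto some simple $\h$-module $N$.

The same argument applies to $Y'=pU(\g)\subset\cL(M,N)$ and the right action of
$Z(\h)$. Thus $Y'=\bigoplus_\psi Y'_\psi$, and each $Y'_\psi$ is generated as a
left module by a finite-dimensional $H$-submodule $E_\psi$. The common kernel of
the elements of $Y'$ is a proper $\g$-submodule of $M$, so it is zero. As
$Y'_{\psi'}$ vanishes on $M_\psi$ for $\psi'\ne\psi$, evaluation gives an
embedding $M_\psi\to E_\psi^*\otimes N$. The module
$E_\psi^*\otimes N=(E_\psi^*\otimes R)N$ has no nonzero small submodule, by
adjunction. By Lemma \ref{L:density}(c), each nonzero $M_\psi$ contains a simple
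submodule.
\end{proof}

\about{Multiplicity one}
We can now combine the two ingredients.

\begin{proof}[Proof of Theorem \ref{T:A}]
Choose $\mu$ with $\Ann L(\mu)=\Ann N$. Every simple $\g$-module containing $N$
is of the form $M(Y,N)$. Applying \eqref{E:mult} with $S=\fr$, once to $N$ and
once to $L(\mu)$, we get
\[
\Hom_\h\bigl(N,M(Y,N)\bigr)\cong\Hom_{U\text{-}U}(\fr,Y)
\cong\Hom_\h\bigl(L(\mu),M(Y,L(\mu))\bigr).
\]
By Theorem \ref{T:hw} the last space has dimension at most one, which proves
(i).

The central character of $M(Y,N)$ depends only on $Y$. So the same isomorphisms
show that the number in (iii) does not change when $N$ is replaced by $L(\mu)$.
By Theorem \ref{T:hw} it is at most the number of $B$-orbits on $\cB$, which is
the stated sum by \cite{Has04} or Lemma \ref{L:orbits} below. Part (ii) follows
from (i), Proposition \ref{P:exists}, Theorem \ref{T:class} and Proposition
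\ref{P:translates}.
\end{proof}

\section{Enumeration by interlacing partitions}

\about{Orbits and matchings}
A \emph{matching} is an injective map $\sigma\colon D\to\{1,\dots,n+1\}$ defined
on a subset $D\subset\{1,\dots,n\}$. Let $O$ be a $B$-orbit on $\cB$, with
$x,\fa,\fu,\fc$ as in \S\ref{conormal}. The nonzero $\ft$-weights of $\fq$ are
$\pm\varepsilon_1,\dots,\pm\varepsilon_n$. By Lemma \ref{L:conormal}(a), exactly
$\dim\fa$ of the $\varepsilon_i$ are nonzero on $\fa$. Hence $\fa$ is the span
$\fa_D$ of the matrix units $E_{ii}$ with $i$ in some set $D$, and the weights
of $\fw$ are $\eta_i\varepsilon_i$, $i\in D$, for some signs $\eta_i$.

For $i\in D$, the idempotent $E_{ii}$ acts nontrivially on exactly one step of
the flag $x$, say the $\sigma(i)$-th, and this defines a matching $\sigma$. The
image of $\fb\cap\fb_x$ in $\fb_x/\fn_x\oplus\fb/\fn=\CC^{n+1}\oplus\CC^n$ is
spanned by the vectors $(e_{\sigma(i)},e_i)$, so $\sigma$ depends only on $O$.
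The orbits were first classified in \cite{Has04}; we need the result in the
following form.

\begin{Lemma}\label{L:orbits}
The map $O\mapsto\sigma$ is a bijection from $B$-orbits on $\cB$ to matchings.
The stabilizer in $B$ of any point of $\cB$ is connected.
\end{Lemma}
\begin{proof}
Given $\sigma$, let $\cB_\sigma$ be the set of $\fa_D$-stable flags on whose
$\sigma(i)$-th step $E_{ii}$ is nonzero for all $i\in D$. This is the flag
variety of the span of the $e_j$ with $j\notin D$. The centralizer of $\fa_D$ in
$\fb$ is $\fa_D\oplus\fb_0$, where $\fb_0$ is the Lie algebra of a Borel
subgroup $B_0$ of $\GL(n-|D|,\CC)$. The group $B_0$ has an open orbit on
$\cB_\sigma$, which consists of the points $x$ with $\fb_0\cap\fb_x=0$.

At such a point $\fa_D$ is its own centralizer in $\fb\cap\fb_x$, so the orbit
$Bx$ has matching $\sigma$. Conversely, the base point $x$ of an orbit with
matching $\sigma$ lies in $\cB_\sigma$, and $\fb_0\cap\fb_x=0$ because $\fu$ has
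no zero weight, by Lemma \ref{L:conormal}(b). This proves the first statement.
A stabilizer is connected because it is open in an affine space of matrices.
\end{proof}

\about{The coherent continuation representation}
Let $\nu=(\lambda,\lambda')\in\CC^{n+1}\oplus\CC^n$ be a weight of $\tg$ with
$\nu+\rho$ regular. Let $W$ be its integral Weyl group, put
$\Xi=\nu+\rho+\ZZ^{2n+1}$, and let $\xi_0$ be the antidominant element of
$W(\nu+\rho)$. We call a matching \emph{admissible} if
$\lambda_{\sigma(i)}+\lambda'_i\in\ZZ$ for all $i\in D$. The group $W$ permutes
the admissible matchings.

Let $\mathsf K$ be the rational Grothendieck group of $(\tg,H)$-modules of
finite length, and $\mathsf K_\xi$ the span of the simple modules with
infinitesimal character $\xi$. A \emph{coherent family} is a function
$\Theta\colon\Xi\to\mathsf K$ such that $\Theta(\xi)\in\mathsf K_\xi$ and
$E\otimes\Theta(\xi)=\sum_\omega\Theta(\xi+\omega)$ for every
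$(G\times H)$-module $E$, the sum being over the weights of $E$ with
multiplicity. The group $W$ acts on coherent families by
$(w\Theta)(\xi)=\Theta(w^{-1}\xi)$. Evaluation at $\xi_0$ is injective, and it
carries $1+s$ to the wall-crossing functor for each simple reflection $s$ of
$W$. These are formal consequences of the translation principle, see
\cite[Chapter 7]{Vog81} and \cite{BG80}.

\begin{Proposition}\label{P:coh}
Evaluation at $\xi_0$ identifies the space of coherent families with
$\mathsf K_{\xi_0}$. As a representation of $W$, this space is isomorphic to the
permutation representation on the set of admissible matchings.
\end{Proposition}
\begin{proof}
We use the standard modules of \cite{BB81,HMSW87}. A matching $\sigma$
determines an $H$-orbit $\tilde O$ on $\cB\times H/B$, with base point $(x,B)$.
Its stabilizer is connected with Lie algebra $\fa\oplus\fu$, and its normal
space is $\fc^*$. It is affinely embedded, because $B$-orbits are affine. For
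$\xi\in\Xi$, the orbit carries an irreducible equivariant connection compatible
with $\cD_\xi$ if and only if $\xi+\rho$ is integral on the vectors
$(e_{\sigma(i)},e_i)$, that is, if and only if $\sigma$ is admissible. The
connection is then unique, and its fiber is the character $(\xi+\rho)|_\fa$. Let
$\mathcal I(\sigma,\xi)$ be its direct image, and put
\[
\Theta_\sigma(\xi)=\sum_p(-1)^p
\bigl[H^p(\cB\times H/B,\ \mathcal I(\sigma,\xi))\bigr].
\]
Since $E\otimes\mathcal I(\sigma,\xi)$ has a filtration with factors
$\mathcal I(\sigma,\xi+\omega)$, this is a coherent family. By the
Beilinson-Bernstein classification, the $\Theta_\sigma(\xi_0)$ form a basis of
$\mathsf K_{\xi_0}$. This proves the first statement and shows that the
$\Theta_\sigma$ form a basis of the coherent families.

By Lemma \ref{L:finite} we can attach to a coherent family $\Theta$ the function
$\xi\mapsto\dim\Theta(\xi)^H$, and this assignment is $W$-equivariant. Let us
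compute the function $f_\sigma$ attached to $\Theta_\sigma$. The filtration of
$\mathcal I(\sigma,\xi)$ by normal degree has as factors the direct images of
the homogeneous vector bundles on $\tilde O$ with fibers
$F_j=\CC_{\xi+\rho}\otimes\det\fc^*\otimes\Sym^j\fc^*$. The $H$-invariants in
the cohomology of such a bundle are $H^\bullet(\fu,F_j)^\fa$. Denote the
coordinates of a point $\xi\in\Xi$ by $\xi_j$ for $\g$ and $\xi'_i$ for $\h$. By
\eqref{E:euler} there are constants $b_i$, depending only on $\sigma$, such that
the numbers $\xi_{\sigma(i)}+\xi'_i+b_i$ are integers and
\[
f_\sigma(\xi)=
\begin{cases}
1&\text{if }\eta_i(\xi_{\sigma(i)}+\xi'_i+b_i)\ge0\text{ for all }i\in D,\\
0&\text{otherwise.}
\end{cases}
\]

We now work modulo the $W$-stable space of functions supported on finitely many
affine hyperplanes. Put
$s_{ji}=\operatorname{sign}\operatorname{Re}(\xi_j+\xi'_i)$ and
$s_\sigma=\prod_{i\in D}s_{\sigma(i)i}$. Then
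\[
f_\sigma=\prod_{i\in D}\frac{1+\eta_is_{\sigma(i)i}}2 ,
\]
which is a nonzero multiple of $s_\sigma$ plus a combination of the $s_\tau$
with $\tau$ a proper restriction of $\sigma$. Restrictions of admissible
matchings are admissible, and $W$ permutes the $s_\sigma$ as it permutes
matchings. So it only remains to show that the $s_\sigma$ are linearly
independent.

A linear relation among them would hold on every chamber of the arrangement of
the hyperplanes $\xi_j+\xi'_i=0$ in $\RR^{2n+1}$. Let $\sigma$ be maximal among
the matchings occurring in the relation. A generic point of the subspace
$\{\xi_{\sigma(i)}+\xi'_i=0,\ i\in D\}$ lies on no other hyperplane of the
arrangement. Take the alternating sum of the relation over the $2^{|D|}$
chambers adjacent to this point. This sum kills $s_\tau$ unless $\tau$ extends
$\sigma$, and it does not kill $s_\sigma$, which is a contradiction.
\end{proof}

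\begin{proof}[Proof of Theorem \ref{T:B}(iii)]
Write $J=I(\lambda)$ and $I=I(\mu)$, and put $\lambda'=(-\mu_n,\dots,-\mu_1)$.
The antipode of $U(\h)$ sends $I$ to $I(\lambda')$. Reversing and negating a
sequence preserves its Robinson-Schensted shape, so
$\sh_{-c}(\lambda')=\alpha^c$. By Theorem \ref{T:class}, we have to count the
simple $(\tg,H)$-modules whose annihilator in $U(\tg)$ is $I(\nu)$, where
$\nu=(\lambda,\lambda')$.

We apply Section \ref{S:translates} with $K=G\times H$. A translate of a simple
$(\tg,H)$-module is again a $(\tg,H)$-module. By Proposition
\ref{P:translates}(c), each translation class has a shape, and the number we
want is the number of classes of simple $(\tg,H)$-modules of shape $\sh(\nu)$.
Since this depends only on the shape, we may assume that $\nu+\rho$ is regular.

Filter $\mathsf K_{\xi_0}$ by the value of $d$ on annihilators. By Proposition
\ref{P:translates}(b), the filtration is $W$-stable, and the associated graded
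representation is a direct sum indexed by the translation classes that meet
$\mathsf K_{\xi_0}$. Wall-crossing functors are composed of functors $E\otimes-$
and projections to central characters. So the same statement shows that their
matrices on the summand of a module $Y$ depend only on $\Ann Y$, and can be
computed on a highest weight module with this annihilator. By Theorem
\ref{T:shapes}(a),(c), the summand is the irreducible representation labelled by
the shape of the class. Hence the number we want is the multiplicity of
$[\sh(\nu)]$ in $\mathsf K_{\xi_0}$.

We have $W=\prod_c\fS_{a_c}\times\fS_{b_c}$, where $a_c=|\beta^c|$ and
$b_c=|\alpha^c|$. An admissible matching is a choice, for each $c$, of a partial
bijection between a set of size $a_c$ and a set of size $b_c$. Denote by $\circ$
the induction product. The permutation representation of $\fS_a\times\fS_b$ on
partial bijections is
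\[
\bigoplus_{k}\operatorname{Ind}_{\fS_k\times\fS_{a-k}\times\fS_{b-k}}
^{\fS_a\times\fS_b}\mathbf 1
=\bigoplus_k\bigoplus_{|\gamma|=k}
\bigl([\gamma]\circ[(a-k)]\bigr)\boxtimes\bigl([\gamma]\circ[(b-k)]\bigr),
\]
with $\fS_k$ embedded diagonally. By Pieri's rule, the multiplicity of
$[\beta]\boxtimes[\alpha]$ in it is the number of $\gamma$ with
$\gamma\prec\beta$ and $\gamma\prec\alpha$. The result now follows from
Proposition \ref{P:coh}.
\end{proof}

\about{Gelfand-Tsetlin modules with a given annihilator}
Let $M$ be a simple Gelfand-Tsetlin $\gl(m,\CC)$-module and let $v$ be a tableau
in its support, normalized as in \cite{FGRZ18}. Let $t_k^c$ be the number of
entries of the $k$-th row of $v$ that lie in $c\in\CC/\ZZ$. The family
$t=(t_k^c)$ does not depend on $v$, and we call it the \emph{type} of $M$. Fixing
a block $\mathsf{GT}_\zeta$ in the sense of \cite{FO14,FGRZ18} amounts to fixing
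a type and a central character.

\begin{Corollary}\label{C:GT}
Let $J$ be a primitive ideal of $U(\gl(m,\CC))$. The number of simple
Gelfand-Tsetlin modules of type $t$ with annihilator $J$ equals the number of
ways to choose, for each $c\in\CC/\ZZ$, partitions
\[
\alpha^{1,c}\succ\gamma^{1,c}\prec\alpha^{2,c}\succ\gamma^{2,c}\prec\cdots
\succ\gamma^{m-1,c}\prec\alpha^{m,c}=\sh_c(J)
\]
with $|\alpha^{k,c}|=t_k^c$ for all $k$.
\end{Corollary}
\begin{proof}
The case $m=1$ is clear, so let $m=n+1$. By Theorem \ref{T:A}(ii), a simple
Gelfand-Tsetlin $\g$-module contains a simple $\h$-module $N$. This is a
Gelfand-Tsetlin module whose type is $t$ with the last row removed. Conversely,
let $N$ be any simple Gelfand-Tsetlin $\h$-module of that type. By \cite{Kos75},
tensoring with $E$ preserves the local finiteness of each $Z(\gl(k,\CC))$ and
shifts infinitesimal characters by integral weights. So the translates of $N$,
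and the simple $\g$-modules lying over $N$, are Gelfand-Tsetlin modules with the
same $t_k^c$ for $k\le n$.

By Proposition \ref{P:translates}(c), the translation classes of such $N$ with a
given shape $\alpha$ are in bijection with those $N$ whose annihilator is one
fixed ideal of shape $\alpha$. Their number is known by induction, and Theorem
\ref{T:B}(iii) counts the modules with annihilator $J$ over each class. Summing
over $\alpha$ gives the result.
\end{proof}

\begin{Example}
Take the integral type and a regular integral central character. The primitive
ideals of shape $\beta$ are then as many as the standard tableaux of that shape.
The table gives the number of simple Gelfand-Tsetlin modules for one ideal of
each shape, with shapes listed in decreasing lexicographic order, and the
resulting total.
\begin{center}
\begin{tabular}{|c|l|l|r|}
\hline
$m$ & modules per ideal & ideals per shape & total\\ \hline
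$2$ & $2,1$ & $1,1$ & $3$\\
$3$ & $7,6,1$ & $1,2,1$ & $20$\\
$4$ & $40,46,19,14,1$ & $1,3,2,3,1$ & $259$\\
$5$ & $357,502,335,214,112,30,1$ & $1,4,5,6,5,4,1$ & $6005$\\ \hline
\end{tabular}
\end{center}
The totals agree with those obtained from KLRW algebras in \cite{SW20}.
\end{Example}

\begin{Remark}
Two questions remain open here. First, formula \eqref{E:mult} reduces the problem
of deciding which translates of $N$ embed in $M(Y,N)$ to the case of highest
weight modules, but we do not give a closed combinatorial rule for it. Second,
for orthogonal Lie algebras Theorem \ref{T:hw} gives multiplicity one only for
highest weight submodules. Proposition \ref{P:typeA} fails in that case, because
centralizers of nilpotent elements can be disconnected, and we do not know
whether Theorem \ref{T:A}(i) holds for all simple
$\mathfrak{so}(n,\CC)$-modules $N$.
\end{Remark}

\end{document}
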